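\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\pf}{\noindent {\bf Proof}. }
\newcommand{\epf}{\hfill $\Box$ \bigskip}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\Sing}{{\rm Sing}}

\begin{document}

\centerline{\bf RATIONAL POINTS ON QUARTICS, QUINTICS AND SEXTICS}

\bigskip

\centerline{Claude. Autonomous unpublished manuscript}

\bigskip

\tableofcontents

\section{Introduction}

Faltings' theorem says that a curve with ample canonical bundle has few
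rational points. When the anticanonical bundle is ample one expects the
opposite, in every dimension. Say that rational points on a variety $X$
over a number field $K$ are {\em potentially dense} if $X(K')$ is Zariski
dense for some finite extension $K'$ of $K$. Harris and Tschinkel
\cite{HT} formulated the

\begin{conj}\label{fano}
Rational points are potentially dense on every smooth Fano variety over a
number field.
\end{conj}

A smooth hypersurface of degree $d$ in $\P^n$ is Fano when $d \le n$. For
$d \le 3$ the conjecture follows from unirationality. The main result of
\cite{HT} settles the next case:

\begin{thm}[Harris--Tschinkel]\label{ht}
Rational points are potentially dense on every smooth quartic hypersurface
in $\P^n$, $n \ge 4$, over a number field.
\end{thm}

Two questions suggest themselves: whether smoothness is needed, and
whether the degree can be raised. The first is answered by the

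\begin{thm}\label{quartics}
Let $X \subset \P^n$, $n \ge 4$, be a geometrically integral quartic
hypersurface over a number field, with arbitrary singularities. If $X$ is
not a cone, then rational points on $X$ are potentially dense.
\end{thm}

Here $X$ need not be normal, or even rationally connected. Some condition
is necessary, as the cone over a smooth plane quartic shows. A cone is
birational to the product of its base with a projective space, and an
integral quartic surface is birationally ruled or a K3 surface. So
Theorem~\ref{quartics}, together with Faltings' theorem, decides potential
density for all geometrically integral quartic hypersurfaces except
quartic K3 surfaces and the cones over them.

On the second question we will prove the

\begin{thm}\label{higher}
Let $X \subset \P^n$ be a hypersurface of degree $d$ over a number field.
Rational points on $X$ are potentially dense in each of the following
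cases:

a. $d = 5$, $n \ge 17$ and $X$ is smooth;

b. $d = 6$, $n \ge 75$ and $X$ is smooth;

c. $d = 6$, $n \ge 62$ and $X$ lies in a certain dense Zariski open subset
of the space of sextics.

\noindent Parts a) and b) remain true for $X$ with a singular locus of
dimension $s$, provided $n-s-1$ satisfies the inequality imposed on $n$.
In part a), $X$ is unirational over a finite extension.
\end{thm}

To our knowledge, the best earlier bounds valid for all smooth quintics
and sextics over all number fields were $n \ge 128$ and $n \ge 320$. We
compare with these and other results in the next section.

It should be said that Theorem~\ref{higher} falls well short of
Conjecture~\ref{fano}, which asks for $n \ge d$. Our argument for quintics
starts from a $3$-plane in $X$, and a general quintic in $\P^{16}$ has
none. We prove nothing new in degrees $d \ge 7$, or for quartic K3
surfaces.

\section{Hypersurfaces of low degree}\label{survey}

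We review here the three known sources of dense sets of rational points on
hypersurfaces, and then list the results we will quote.

\subsection*{Elliptic fibrations}

The proof of Theorem~\ref{ht} projects $X$ from a line, and shows that the
line gives a multisection of infinite order of the resulting family of
plane cubics. Bogomolov and Tschinkel applied the same principle to double
Veronese cones and to elliptic K3 surfaces \cite{BT1}, \cite{BT2}, and
Cheltsov and Tschinkel to special sextic double solids \cite{CT}. Certain
quartics and quintics singular along a linear space are treated by
Massarenti \cite{Mas}. We keep the fibration of \cite{HT} but change the
multisection. Ours can be made to pass through a prescribed general point,
so no study of singular fibers is needed.

\subsection*{Unirationality}

Every smooth hypersurface of degree $d$ is unirational when $n$ is large
\cite{HMP}; by \cite{BR}, $n \ge 2^{d!}$ suffices. For {\em general}
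hypersurfaces much less is needed. The constructions use lines meeting $X$
to order $d-1$ at a point, and go back to Morin \cite{Morin} and Segre
\cite{Segre}. A general quintic containing a $3$-plane is unirational
\cite{Morin}, \cite{CMM}. Thus the construction behind
Theorem~\ref{higher}a) is classical, and what we add is that it works for
every smooth quintic. Cheng \cite{Cheng} iterates the construction in all
degrees. For sextics his method needs a $6$-plane, which a general sextic
contains only when $n \ge 138$. We use the first two steps of his
iteration, and his way of proving dominance by polar equations. The
remaining steps are replaced by arithmetic, and a $4$-plane then suffices.

\subsection*{The circle method}

By the theorem of Birch \cite{Birch}, extended to number fields by Skinner
\cite{Skinner}, a smooth hypersurface with $n \ge (d-1)2^d$ satisfies weak
approximation. This gives the bounds $128$ and $320$. For refinements over
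$\Q$ see \cite{BP} and \cite{DW}.

\subsection*{Results used below}

\begin{thm}[Debarre--Manivel \cite{DM}]\label{planes}
Over an algebraically closed field, forms of degrees $d_1,\dots,d_s \ge 1$
on $\P^m$ vanish on a common $r$-plane whenever $m \ge 2r+s$ and
$(r+1)(m-r) \ge \sum \binom{d_i+r}{r}$.
\end{thm}

\begin{thm}[Heath-Brown \cite{HB}]\label{hb}
Over a number field, a smooth complete intersection of three quadrics in
at least $19$ variables satisfies the Hasse principle and weak
approximation.
\end{thm}

\begin{thm}[Browning--Vishe \cite{BV}, Koll\'ar \cite{Kcubic}]\label{bv}
Over a number field $K$, a smooth cubic hypersurface in at least $10$
variables has a $K$-point, and is therefore unirational over $K$.
\end{thm}

We also use the standard theory of rational curves on a smooth projective
variety $Y$ in characteristic zero \cite{Kbook}. Rational curves of
bounded degree through a general point are free. The deformations of a
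free curve $L$ that pass through a given point of $L$ form a smooth family
of dimension $-K_Y \cdot L - 2$. By \cite{GHS} and
\cite[IV.6.10]{Kbook}, a rationally connected variety over the function
field of a curve over an algebraically closed field has dense rational
points, and the base of the maximal rationally connected (MRC) fibration
is not uniruled.

Geometric statements refer to $\Qb$; we pass to $\C$ to check them when
convenient. We write $\P^n = \P V$ and use one letter for a vector and the
point it defines. If $F$ is an equation of $X$, we define forms $F_j$ by
$$
F(x+tv) \; = \; \sum_{j=0}^{d} F_j(x;v)\, t^j \, .
$$
When $F_0, \dots, F_{d-2}$ vanish at $(x,v)$, we have
$F(\alpha x + \beta v) = \beta^{d-1}(\alpha F_{d-1} + \beta F_d)$. The
line $\overline{xv}$ then either lies on $X$ or meets it in $(d-1)x$ and
the {\em residual point}
\begin{equation}\label{residual}
\rho(x,v) \; = \; F_d(x;v)\, x - F_{d-1}(x;v)\, v \, .
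\end{equation}

\section{Asymptotic lines}\label{asymptotic}

A line is {\em asymptotic} to a hypersurface at a smooth point $x$ if it
has contact of order at least $3$ there, that is, if its direction is
isotropic for the second fundamental form. We start with a classical fact
about surfaces.

\begin{lm}\label{surface}
Let $S \subset \P^3$ be an integral quartic surface whose second
fundamental form is generically nondegenerate. Consider an irreducible
family of pairs $(x,L)$, dominating $S$, with $L$ asymptotic at $x$.
Suppose that the general $L$ does not lie on $S$. Then its contact at $x$
has order exactly $3$, and the residual points are dense in $S$.
\end{lm}

\pf For a nondegenerate binary quadratic form, an isotropic direction is
its own orthogonal complement. We use this twice.

Write $S$ locally as a graph $z = f(u)$, $u \in \C^2$, and let $\gamma$ be
an integral curve of the given field of directions. Differentiating
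$f''(\gamma',\gamma') = 0$ gives
$$
f'''(\gamma',\gamma',\gamma') + 2f''(\gamma',\gamma'') \; = \; 0 \, .
$$
If the contact is always at least $4$, the first term vanishes, and
$\gamma''$ is proportional to $\gamma'$. Then $\gamma$ is straight and $f$
is affine along it. So $L \subset S$, a contradiction.

If the residual points are not dense, then through a general $(x,L)$ there
is a curve $(x(t),L(t))$ with constant residual point $y \ne x$. All the
tangent planes along $x(t)$ contain $y$. Differentiating this condition
shows that $x'$ is orthogonal to $y-x$ for the second fundamental form.
Hence $x'$ is proportional to $y - x$, and $x(t)$ moves along $L$. Again
$L \subset S$. \epf

From here to the end of section~\ref{pointsquartics}, $X \subset \P^n$ is
an integral quartic of dimension $m = n-1 \ge 3$ which is not a cone. Let
$r$ be the rank of its second fundamental form at a general point; this is
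the dimension of the image of the Gauss map. Let $X^\circ$ be the set of
smooth points where the rank is $r$. For $x \in X^\circ$, let $\T_x$ be
the tangent hyperplane and $Q_x \subset \P^{m-1}$ the quadric of
asymptotic lines at $x$. These quadrics form a bundle $Z \to X^\circ$. If
$r \ge 3$, each $Q_x$ is integral of dimension $m-2$, and $Z$ is
irreducible.

\begin{lm}\label{sweep}
Suppose $r \ge 3$. Then $F_3$ does not vanish identically on $Z$, and
$\rho : Z \dashrightarrow X$ is dominant. For general $x$, the map $\rho$
takes $Q_x$ birationally onto a subvariety $R_x \subset X$.
\end{lm}

\pf Let $S$ be the section of $X$ by a general $\P^3$. At a general point
it has two distinct asymptotic lines, and each is a general point of $Z$.
If the general line of $Z$ lay on $X$, then $S$ would be doubly ruled,
hence a quadric. So Lemma~\ref{surface} applies and gives the first two
assertions. Projection from $x$ inverts $\rho|_{Q_x}$ where $F_3 \ne 0$.
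\epf

\section{Quartics that are not rationally connected}

A badly singular quartic may fail to be rationally connected without being
a cone. For example, if $f$ is a binary quartic with distinct roots, then
$$
(x_2^2 + \dots + x_n^2)^2 \; = \; f(x_0,x_1)
$$
is not a cone, and it dominates the elliptic curve $w^2 = f$. We now show
that nothing worse occurs. (For threefolds with isolated non-rational
singularities, compare Ishii \cite{Ishii}.)

\begin{prop}\label{structure}
Either $X$ is birational to $B \times \P^{m-1}$ for a curve $B$ of genus
at most $1$, or $X$ is rationally connected and $r \ge 3$.
\end{prop}

Fix a resolution $\tilde X \to X$ which is an isomorphism over the smooth
locus. Let $H$ be the hyperplane class and $S$ the section of $X$ by a
general $\P^3$. The minimal resolution of the normalization of $S$ has
canonical class $-\Delta$ with $\Delta$ effective, and $\Delta = 0$
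exactly when $S$ is normal with rational double points. So $S$ is either a
K3 surface with rational double points or birationally ruled.

\begin{lm}\label{curvebase}
If the base $B$ of the MRC fibration of $\tilde X$ is a curve, then $B$
has genus $1$ and $X$ is birational to $B \times \P^{m-1}$.
\end{lm}

\pf The genus $g$ of $B$ is positive, so $\tilde X \to B$ is a morphism.
Let $\tilde\Phi$ be a general fiber, $\Phi \subset X$ its image and
$e = \deg \Phi$. Since $S$ dominates $B$, it is not a K3 surface. It is
therefore ruled, and its rulings are contracted in $B$. The curve
$\Phi \cap \P^3$ is integral by Bertini's theorem, so it is rational.

Cutting by general hyperplanes gives smooth varieties
$\tilde\Phi = Y_{m-1} \supset \dots \supset Y_1 \cong \P^1$. For $j \ge 2$
we have $H^1(Y_j,-H) = 0$ by Kawamata--Viehweg vanishing. By induction
$H^1(Y_j,\CO) = 0$ and $h^0(Y_j,H) = e+j$. Thus the complete system $|H|$
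maps $\tilde\Phi$ birationally onto a variety of minimal degree $e$, and
projection from $e-1$ general points maps this birationally onto
$\P^{m-1}$. The generic fiber has dense rational points, so this can be
done over the function field of $B$. Hence $X$ is birational to
$B \times \P^{m-1}$.

Now suppose $g \ge 2$. The normalization of a general plane section $C$ of
$S$ has genus at most $3$ and maps to $B$ with degree $e$. By
Riemann--Hurwitz, either $e = 1$, or $e = 2$ and the map is unramified. In
the second case the fibers of $S$ over $B$ are conics. The planes tangent
to a conic form a surface in $(\P^3)^*$ which determines the conic, so
these surfaces sweep out $(\P^3)^*$. A general plane is then tangent to a
fiber at a general point of $S$, and $C \to B$ ramifies there. So $e = 1$.

The fibers are now linear spaces, and $X$ is the image of the projective
bundle of one-dimensional quotients of a rank $m$ quotient $E$ of
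$V^* \otimes \CO_B$. A general plane meets every one of these linear
spaces in a single point. Its $m-1$ equations therefore give an exact
sequence
$$
0 \; \to \; \CO_B^{\,m-1} \; \to \; E \; \to \; A \; \to \; 0 \, ,
$$
where $A$ is a line bundle of degree $4$. The net $W \subset H^0(A)$ that
maps $B$ birationally onto $C$ lifts to $E$. So the extension classes,
which lie in $H^1(A^{-1}) = H^0(K_B \otimes A)^*$, annihilate the image of
$$
\mu \, : \, W \otimes H^0(K_B) \; \longrightarrow \; H^0(K_B \otimes A) \, .
$$
We claim that $\mu$ is onto. If $g = 3$, then $C$ is a smooth plane
quartic, $A = K_B$, and this is clear. If $g = 2$, the source and target
have dimensions $6$ and $5$. By the base-point-free pencil trick, the
kernel is the space of $s \in H^0(A \otimes K_B^{-1})$ with
$s \cdot H^0(K_B) \subset W$. It has dimension greater than $1$ only if
$A = K_B^2$ and $W = {\rm Sym}^2 H^0(K_B)$, and that net is not
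birational. This proves the claim.

Thus the sequence splits and $E$ has a trivial quotient. The corresponding
section is contracted to a point lying on all the linear spaces $\Phi$. So
$X$ is a cone, a contradiction. \epf

\noindent {\bf Proof of Proposition~\ref{structure}}. There are two cases.

\medskip

\noindent \underbar{Case 1: $r \le 2$}. The closure $\Phi$ of a general
fiber of the Gauss map is a linear space of dimension $m-r$. So $X$ is
birational to $X^* \times \P^{m-r}$, where $X^*$ is the dual variety. If
$X^*$ is a curve or a ruled surface, Lemma~\ref{curvebase} finishes the
proof. Otherwise $r = 2$, and $S$, which meets a general $\Phi$ once, is
birational to $X^*$. So $S$ is a K3 surface with rational double points.

By \cite{Elkik}, $X$ then has rational Gorenstein, hence canonical,
singularities near $S$. The closed set $N$ where $X$ is not normal with
canonical singularities thus has dimension at most $m-3$. Let $L$ be a
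general line in a general $\Phi$, with strict transform $\tilde L$. It
moves in an $(m-3)$-dimensional family through a general point, so
$$
-K_{\tilde X} \cdot \tilde L \; \ge \; m-1 \, .
$$
If $L$ missed $N$, we would have
$-K_{\tilde X} \cdot \tilde L \le -K_X \cdot L = m-2$. So $L$ meets $N$,
and $\Phi \cap N$ has dimension $m-3$. Then one component of $N$ lies on
every general $\Phi$, and $X$ is a cone. This is a contradiction.

\medskip

\noindent \underbar{Case 2: $r \ge 3$}. The rational varieties $R_x$ have
codimension $2$ and sweep out $X$, so the base of the MRC fibration has
dimension at most $2$. By Lemma~\ref{curvebase} we need only exclude
dimension $2$. Assume this is the dimension, and write $\Phi_y \subset X$
for the closure of the fiber through a very general point $y$. For very
general $(x,v) \in Z$ and $y = \rho(x,v)$, we have $R_x = \Phi_y$.

Suppose $x \in R_x$ for general $x$. Then $R_x = \Phi_x$, and likewise
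$R_y = \Phi_y$. Hence $x \in R_y$, and the line $\overline{xy}$ is
asymptotic at both $x$ and $y$. It therefore lies on $X$, contrary to
Lemma~\ref{sweep}.

Suppose instead $x \notin R_x$. By (\ref{residual}), $F_4$ then vanishes
wherever $F_1$, $F_2$ and $F_3$ do. So $X$ contains a cone of dimension
$m-2$ with vertex $x$. Its lines lie in $\Phi_x$, so $\Phi_x$ is this
cone. Being smooth at $x$, it is a linear space. The same is then true of
$\Phi_y = R_x$. But $R_x$ projects birationally onto the quadric $Q_x$,
which is not linear. \epf

\section{Rational points on quartics}\label{pointsquartics}

We can now prove Theorem~\ref{quartics}. Rational points are potentially
dense on $B \times \P^{m-1}$ when $B$ has genus at most $1$. By
Proposition~\ref{structure} we may therefore assume that $X$ is rationally
connected and $r \ge 3$.

By Theorem~\ref{planes}, $X$ contains a line $\ell$. If $X$ is covered by
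lines, we choose $\ell$ not contained in $\Sing\, X$. Since $X$ is not a
cone, projection from $\ell$ is a dominant map
$\pi : X \dashrightarrow \P^{m-1}$. For general $y \in X$ the fiber is
smooth at $y$. Let $C_y$ be its component through $y$, a plane curve of
degree at most $3$.

\begin{lm}\label{horizontal}
For general $x$, the closure of $\pi(R_x)$ is a hypersurface in
$\P^{m-1}$.
\end{lm}

\pf If not, then $C_y \subset R_x \subset \T_x$ for general $y \in R_x$.
As $X$ is not a cone, no point lies on all its tangent hyperplanes. So
$\T_x$ meets $\ell$ in a single point $p$, which varies with $x$. In
particular $\T_x$ does not contain the plane spanned by $\ell$ and $y$,
and $C_y$ must be a line through $p$.

Thus $X$ is covered by lines, and $p$ is a smooth point of $X$ by our
choice of $\ell$. All the lines $C_y$ lie in the tangent hyperplane
$\T_p$, so $R_x \subset \T_p$. The curve $C_x$ is also a line. It lies in
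$\T_x$ and meets $\ell$, so it passes through $p$; hence $x \in \T_p$.
But $x$ and $R_x$ span $\T_x$. So $\T_x = \T_p$, which forces $r \le 1$.
\epf

Choose $(x,v) \in Z(\Qb)$ general and put $y = \rho(x,v)$. If the general
fiber of $\pi$ is a smooth cubic, we require in addition that
\begin{equation}\label{nontorsion}
\CO_{C_y}(H - 3y) \quad \hbox{has infinite order in} \quad
{\rm Pic}^0(C_y) \, .
\end{equation}
This is possible because $\rho$ is dominant and every smooth cubic over
$\Qb$ has infinitely many $\Qb$-points with this property. Again by
dominance, there is a general point $x' \in X(\Qb)$ for which $\pi(R_x)$
and $\pi(R_{x'})$ have different closures.

Since $X$ is rationally connected, there is a map $\P^1 \to X$ over $\Qb$
through $x$ and $x'$. Let $T$ be the pullback of the quadric bundle $Z$.
It is irreducible of dimension $m-1$, and rational by Tsen's theorem. The
closure of the image of $\pi \circ \rho : T \dashrightarrow \P^{m-1}$
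contains two distinct hypersurfaces, so this map is dominant. The family
$$
Y \; = \; \bigl\{ (t,q) : q \in C_{\rho(t)} \bigr\} \; \subset \; T \times X \, ,
$$
defined over a neighborhood of $(x,v)$ in $T$, therefore dominates $X$. It
has the section $t \mapsto \rho(t)$, which passes through smooth points of
the fibers. Let $K'$ be a number field over which all these objects, and a
rational parametrization of $T$, are defined.

If the general fiber of $\pi$ is not a smooth cubic, the curves $C_y$ are
rational. Then $Y$ is rational over $K'$, and we are done. Otherwise the
generic fiber of $Y \to T$ is an elliptic curve with origin $\rho$. The
class $H - 3\rho$ is a $K'(T)$-point of it, and has infinite order because
its specialization (\ref{nontorsion}) does. Its multiples give infinitely
many rational sections, each birational to $T$ over $K'$. So $Y(K')$ is
Zariski dense in $Y$, and $X(K')$ is Zariski dense in $X$. \epf

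\section{Quintic hypersurfaces}

Let $X$ be as in Theorem~\ref{higher}a), possibly singular. Its section by
a general $\P^{17}$ is smooth. This section contains a $3$-plane by
Theorem~\ref{planes}, since $4 \cdot 14 = \binom{8}{3}$. It is thus enough
to prove the

\begin{thm}\label{quintic}
Let $X \subset \P^n$ be a quintic over $K$ with
$\dim \Sing\, X \le n-5$. If the smooth locus of $X$ contains a $3$-plane
$\Lambda$ defined over $K$, then $X$ is unirational over $K$.
\end{thm}

Let $P \cong \P^{n-4}$ parametrize the $4$-planes containing $\Lambda$.
The $4$-plane $b$ meets $X$ in $\Lambda$ and a residual quartic threefold
$X_b$. The quartic surfaces $S_b = X_b \cap \Lambda$ form the linear
system spanned by the partial derivatives of $F$ along $\Lambda$. It has
no base points, so it defines a finite morphism, and $n \ge 7$. For
general $b$, both $X_b$ and $S_b$ are smooth by generic smoothness. Put
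$$
\CS \; = \; \bigl\{ (x,b) : x \in S_b \bigr\} \, .
$$
For a flag $x \in L \subset \Lambda$, with $L$ a line, contact of order at
least $3$ between $L$ and $S_b$ at $x$ is given by three linear conditions
on $b$. Over a dense open set of flags, the solutions $(x,L,b)$ form a
projective bundle $\CI$. It is rational over $K$. The main point is the

\begin{lm}\label{dominant}
The projection $\CI \to \CS$ is dominant.
\end{lm}

\pf Suppose not, and fix a general $x \in \Lambda$. The fiber $\CS_x$ is a
$\P^{n-5}$, and $\dim \CI_x \ge n-5$. The morphism given by our linear
system is an immersion at $x$, so the surfaces singular at $x$ have
codimension $3$ in $\CS_x$. The fibers of $\CI_x \to \CS_x$ have dimension
at most $2$, so its image has codimension at most $2$. A general surface
$S_b$ in this image is therefore smooth at $x$. The fiber over it has
positive dimension, and so is dense in the pencil of tangent lines. It
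follows that the image of $\CI$ is dense in a divisor $D \subset \CS$, and
that at a general $(x,b) \in D$ the surface $S_b$ is smooth with zero
second fundamental form.

If $D$ dominates $P$, the Gauss map of a general $S_b$ contracts a curve.
This is impossible for a smooth quartic surface. Otherwise $D$ maps onto a
divisor in $P$ with two-dimensional fibers, and the corresponding surfaces
$S_b$ contain planes. A general pencil then has a member containing a
plane, so its base curve contains a line. But this base curve is a smooth
complete intersection of degree $16$, and so is irreducible. \epf

\noindent {\bf Proof of Theorem~\ref{quintic}}. Let $(x,L,b) \in \CI$ be
general. By Lemma~\ref{dominant}, $b$ is general in $P$ and $x$ is general
on the K3 surface $S_b$. The asymptotic lines to $X_b$ at $x$ form a plane
conic. It meets the line of directions tangent to $S_b$ in two distinct
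points, one of which is $L$. So $L$ is a smooth point of the conic. Let
$Q$ be the component through $L$. The curves $Q$ form a family of smooth
rational curves with a section over an open subset of $\CI$, and the total
space is rational over $K$. We show that the residual point map of the
quartics $X_b$ sends this total space dominantly to $X$.

As $S_b$ is not ruled, $L$ has contact exactly $3$ by
Lemma~\ref{surface}. So $Q$ maps birationally onto a rational curve
$R \subset X_b$. The lines on $X_b$ have anticanonical degree $1$, so they
are not free and sweep out at most a surface. This surface does not
contain $S_b$, and hence no line of $X_b$ passes through $x$. By
(\ref{residual}), any zero on $Q$ of the cubic Taylor coefficient of $X_b$
is then mapped to $x$. Thus $x \in R$.

Now fix $b$, and let $(x,L)$ vary in a component of the fiber of $\CI$
over $b$. The curves $R$ sweep out an irreducible variety containing
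$S_b$. It is not $S_b$ itself, because a K3 surface is not uniruled. So it
is $X_b$. \epf

\section{Three quadrics and a cubic}

The arithmetic needed for sextics is contained in the following statement.
Linear spaces are built in the quadrics by Leep's induction \cite{Leep}.
The device of restricting a cubic to such a linear space has been used
before; see \cite{BDH}, and \cite{BCR}, where Theorem~\ref{bv} is also
applied.

\begin{prop}\label{arithmetic}
Let $K$ be a totally imaginary number field. Let $Q \subset \P^{56}$ be a
smooth complete intersection of three quadrics and $C$ a cubic
hypersurface meeting $Q$ transversely, both defined over $K$. Then the
$K$-points of $Q \cap C$ are Zariski dense.
\end{prop}

\pf First, a smooth complete intersection of three quadrics in at least
$21$ variables has dense $K$-points. By Theorem~\ref{hb} it suffices to
find a point over each $p$-adic completion. There, two quadratic forms in
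$9$ variables have a common zero \cite{BLM}. If the first two forms vanish
on a subspace $M$ of dimension $j \le 4$, then their common orthogonal
space modulo $M$ has dimension at least $21-3j \ge 9$, and $M$ can be
enlarged. We reach a subspace of dimension $5$, and the third form has a
zero on it.

Now let $q_1,q_2,q_3$ be the symmetric bilinear forms defining $Q$, and
$c$ the cubic form. Let $\CW_j$ be the variety of $j$-tuples of vectors
$(w_1,\dots,w_j)$ such that all $q_a(w_i,w_k)$ vanish and the $3j$ linear
forms $q_a(w_i,\cdot\,)$ are independent. Thus $\CW_1$ is the punctured
cone over $Q$. By the Jacobian criterion, each projection
$\CW_{j+1} \to \CW_j$ is smooth.

For a tuple in $\CW_j$ with span $M$, the three forms descend to the space
$M^\perp/M$, of dimension $57-4j$. Let $Q_M$ be their projective zero
scheme there. Let $\CW_j^\circ$ be the open set where $Q_M$ is a smooth
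complete intersection, for the tuple and for all its initial segments.
Over a point of $\CW_j^\circ$, the fiber of $\CW_{j+1}$ consists of all
vectors lifting a point $y \in Q_M$. The next intersection of quadrics is
the scheme of lines on $Q_M$ through $y$. For general $y$ these lines are
free, so that scheme is smooth of the expected dimension. Since
$57 - 4j \ge 21$ for $j \le 9$, it follows by induction that
$\CW_{10}^\circ$ is nonempty, geometrically integral, and has dense
$K$-points.

Consider the map
$$
\epsilon \, : \, \CW_{10} \times (\A^{10} \setminus 0) \; \to \; \CW_1 \, ,
\qquad (w,t) \; \mapsto \; \sum t_i w_i \, .
$$
Locally in $t$, the action of ${\rm GL}_{10}$ on $\CW_{10}$ turns it into
the projection to $w_1$. So $\epsilon$ is smooth, and the divisor
$c \circ \epsilon = 0$ is smooth over the punctured cone on $Q \cap C$. By
generic smoothness, the cubic form $c(\sum t_iw_i)$ is nonsingular for all
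$w$ in a dense open subset of $\CW_{10}^\circ$. By Theorem~\ref{bv}, the
part of the divisor over this subset has dense $K$-points. Its image is a
nonempty open subset of the irreducible cone over $Q \cap C$. \epf

\section{A rank calculation}\label{rank}

From now on $F$ is a nonsingular sextic form on $V$, and
$N = \dim V = n+1 \ge 63$. Dimensions of subsets of $V$, $V^2$ and $V^3$
are affine dimensions.

The {\em singular set} of a system of $k$ forms on $V$ is the cone where
their differentials are linearly dependent. The {\em rank} of the system
is the codimension of this cone. Passing to a subsystem does not lower the
rank. If the rank is at least $k+2$, the zero scheme is a complete
intersection which is regular in codimension one. It is then a normal
cone, and so is integral.

We will apply this to the forms $F_j(x;\cdot\,)$, and to the forms
$F_{ij}(x;v,\cdot\,)$ defined by
$$
F(x+sv+tw) \; = \; \sum_{i+j \le 6} F_{ij}(x;v,w)\, s^it^j \, .
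$$
The following estimate is a version of Birch's diagonal argument
\cite{Birch}.

\begin{lm}\label{diagonal}
A nontrivial linear combination of the gradients $\nabla_v F_j$,
$j \ge 1$, vanishes on a subset of $V^2$ of dimension at most $N$. A
nontrivial linear combination of the gradients $\nabla_w F_{ij}$,
$j \ge 1$, vanishes on a subset of $V^3$ of dimension at most $2N$.
Consequently, $k$ of the former are dependent on a set of dimension at
most $N+k-1$, and $k$ of the latter on a set of dimension at most
$2N+k-1$.
\end{lm}

\pf Each $\nabla_w F_{ij}$ is homogeneous of total degree $5$, so the zero
set of a combination is a cone. On the subspace $v = \alpha x$,
$w = \beta x$ we have
$$
\sum s^it^j\, \nabla_w F_{ij} \; = \; t\,(1+s\alpha+t\beta)^5\, \nabla F(x) \, .
$$
So $\nabla_w F_{ij}$ is a nonzero constant times
$\alpha^i\beta^{j-1}\nabla F(x)$. For general $\alpha$ and $\beta$, the
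given combination is a nonzero multiple of $\nabla F(x)$. The cone thus
meets this $N$-dimensional subspace only at the origin, and has
codimension at least $N$. The same argument applies to the $F_j$. The last
assertion follows by letting the combination vary in $\P^{k-1}$. \epf

For $x \in V$ put
$$
Z_x \; = \; \bigl\{ v \in V : F_1(x;v) = \dots = F_4(x;v) = 0 \bigr\} \, ,
$$
and let $D_e$ be the closed cone of $x$ with $\dim Z_x \ge N-4+e$. Along a
component of $Z_x$ of that dimension, the four gradients satisfy at least
$e$ independent relations. Counting triples consisting of $x$, $v$ and a
relation, we get $\dim D_e + (N-4+e) + (e-1) \le N+3$ from
Lemma~\ref{diagonal}. That is,
\begin{equation}\label{excess}
\dim D_e \; \le \; 8-2e \qquad (e = 1,2,3) \, .
\end{equation}

To study $Z_x$ we will use the ten forms $F_{ij}(x;v,\cdot\,)$ with
$j \ge 1$ and $i+j \le 4$. They are $F_{13}$, $F_{04}$ and the eight forms
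\begin{equation}\label{eight}
F_{01},\; F_{11},\; F_{21},\; F_{31}; \qquad
F_{02},\; F_{12},\; F_{22}; \qquad F_{03} \, ,
\end{equation}
of which four are linear, three quadratic and one cubic. We make three
definitions.

\begin{itemize}
\item A vector $x$ is {\em regular} if the system $F_1,\dots,F_6$ at $x$
has rank at least $8$, and the set of $(v,w)$ where the ten forms have
dependent differentials in $w$ has dimension at most $N+10$.

\item A pair $(x,v)$ is {\em good} if the ten forms have rank at least
$12$, and the common kernel of the linear forms in (\ref{eight}) contains
a $57$-dimensional subspace on which the three quadrics define a smooth
complete intersection, met transversely by the cubic.

\item A $5$-dimensional subspace $\Lambda \subset V$ on which $F$ vanishes
is {\em admissible} if it contains a regular vector and a good pair, and
$\dim (D_e \cap \Lambda) \le 4-e$ for $e = 1,2,3$.
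\end{itemize}

All the sets whose dimensions are bounded here are cones. By
semicontinuity and the openness of smoothness, each of the three
conditions is Zariski open, also when $F$ is allowed to vary.

\begin{lm}\label{exists}
Every smooth sextic in $\P^{75}$, and a general sextic in $\P^{62}$, has
an admissible subspace.
\end{lm}

\pf For any smooth sextic $X$, a general vector $x$ of the cone over $X$
is regular. Indeed this cone has dimension $N-1$, so by
Lemma~\ref{diagonal} the two singular sets in the definition have
dimensions at most $6$ and $N+10$. A regular vector lies in no $D_e$.

Let $N = 76$. The lines on $X$ cover $X$. So the variety
$F_0 = \dots = F_6 = 0$ in $V^2$ has a component, of codimension at most
$7$, whose general point $(x,v)$ is an independent pair with $x$ regular.
By Lemma~\ref{diagonal}, at this point the singular set of the ten forms
has dimension at most $16$, and that of the forms (\ref{eight}) has
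dimension at most $14$. The kernel of the four linear forms has dimension
$72$. A general $57$-dimensional subspace of it meets the latter singular
set only at the origin. By Bertini's theorem, $(x,v)$ is good.

Let $V' \subset V$ be a general subspace of codimension $3$ containing $x$
and $v$. Since $x \notin D_e$, (\ref{excess}) gives
$$
\dim (D_e \cap V') \; \le \; \max(5-2e,\,1) \; \le \; 4-e
\qquad (e = 1,2,3) \, .
$$
A complement to $\langle x,v \rangle$ in $V'$ defines a $\P^{70}$. By
Theorem~\ref{planes}, the $21$ forms $F_{ij}(x;v,\cdot\,)$ with $j \ge 1$
vanish on a plane in it, because
$$
\sum_{j=1}^{6} (7-j)\binom{j+2}{2} \; = \; 203 \; \le \; 3 \cdot 68 \, .
$$
This plane, together with $x$ and $v$, spans an admissible subspace.

Now let $N = 63$. The pairs $(F,\Lambda)$ with $F|_\Lambda = 0$ form an
irreducible variety, which maps onto the space of sextic forms by
Theorem~\ref{planes}. So it is enough to satisfy each open condition
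separately. Take any smooth sextic, a regular $x$ on it, and a general
$V'$ of codimension $3$ containing $x$. Applying Theorem~\ref{planes} to
$F_1,\dots,F_6$ on a $\P^{58}$, with $209 \le 4 \cdot 55$, we find
$\Lambda \subset V'$ containing $x$. This satisfies all the conditions
except perhaps the existence of a good pair.

For that, choose a basis $e_0,\dots,e_{62}$ with
$\Lambda = \langle e_0,\dots,e_4 \rangle$, and put $x = e_0$, $v = e_1$.
As $F$ varies, the restrictions of the ten forms to
$\langle e_2,\dots,e_{62} \rangle$ are arbitrary forms vanishing on a
fixed projective plane. A general complete intersection of dimension at
least $4$ containing a plane is smooth. This gives the condition on the
forms (\ref{eight}), with a subspace of dimension $61-4 = 57$. For the
rank condition, take ten diagonal forms in the last $58$ variables, with
general coefficients. A given linear relation among their gradients
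confines all but at most three of these variables to finite sets. So the
singular set meets $\langle e_5,\dots,e_{62} \rangle$ in dimension at most
$9+3$, and the rank is at least $46$. \epf

\section{Rational points on sextics}

It remains to prove the

\begin{thm}\label{sextic}
Let $X \subset \P^n$, $n \ge 62$, be a smooth sextic over a totally
imaginary number field $K$. If $X$ has an admissible subspace $\Lambda$
defined over $K$, then $X(K)$ is Zariski dense.
\end{thm}

We will pass rational points from the zeros of (\ref{eight}) to $Z_x$, and
from $Z_x$ to $X$, each time by taking residual points. For $v \in Z_x$,
let $W_{x,v} \subset V$ be the zero set of the forms (\ref{eight}), and
put
$$
R_{x,v} \; = \; W_{x,v} \cap \{ F_{04} = 0 \} \, .
$$
We have $F_k(x;sv+tw) = \sum_{i+j=k} F_{ij}(x;v,w)\,s^it^j$. So $w$ lies
in $W_{x,v}$ exactly when $F_1$, $F_2$ and $F_3$ vanish on the span of $v$
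and $w$, and $F_4(x;sv+tw)$ is divisible by $t^3$. In particular $W_{x,v}$
is stable under $w \mapsto \alpha v + \beta w$, and
$v \in R_{x,v} \subset Z_x$.

\begin{lm}\label{first}
If $(x,v)$ is a good pair defined over $K$, with $v \in Z_x$, then
$R_{x,v}$ has dense $K$-points.
\end{lm}

\pf By the rank condition, $W_{x,v}$ and $R_{x,v}$ are integral, and
$F_{13}$ does not vanish identically on $R_{x,v}$.
Proposition~\ref{arithmetic} applies to a general $57$-dimensional
subspace, defined over $K$, of the kernel of the linear forms. Letting the
subspace vary, we see that $W_{x,v}$ has dense $K$-points. The map
$w \mapsto F_{04}\,v - F_{13}\,w$ sends $W_{x,v}$ to $R_{x,v}$. It is
dominant, because on the cone $R_{x,v}$ it is multiplication by
$-F_{13}$. \epf

\begin{lm}\label{second}
If $(x,v_0)$ is a good pair defined over $K$, with $x$ regular and
$v_0 \in Z_x$, then $Z_x$ has dense $K$-points.
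\end{lm}

\pf Let $E$ be the closed set of $v$ for which the ten forms at $(x,v)$
have rank at most $11$. Since $x$ is regular,
$\dim E \le (N+10) - (N-11) = 21$. Consider
$$
Y \; = \; \bigl\{ (v,w) : v \in R_{x,v_0} \setminus E, \;\;
w \in R_{x,v} \bigr\} \, .
$$
It is defined by nine equations in $(R_{x,v_0} \setminus E) \times V$, and
all its fibers over the first factor are integral of codimension $9$. So
$Y$ is irreducible. The pair $(x,v)$ is good for $v = v_0$, and hence for
general $v \in R_{x,v_0}$. Applying Lemma~\ref{first} to the base and to
the fibers, we find that $Y$ has dense $K$-points.

Finally, $Y$ maps onto $Z_x$. Given $w \in Z_x$, four of the nine
equations hold already. The other five are homogeneous of positive degree
in $v$. Their zeros in the cone $R_{x,v_0}$ have dimension at least
$N-14 > 21$, and so are not all in $E$. \epf

\noindent {\bf Proof of Theorem~\ref{sextic}}. Let $x \in \Lambda(K)$ be
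general. It is regular, and forms a good pair with some
$v_0 \in \Lambda(K) \subset Z_x$. By Lemma~\ref{second}, $Z_x$ has dense
$K$-points. By regularity, $Z_x$ and $R_x = Z_x \cap \{F = 0\}$ are
integral, and $F_5$ does not vanish identically on $R_x$. As in
Lemma~\ref{first}, the residual map (\ref{residual}) from $Z_x$ to $R_x$
is dominant. So $R_x$ has dense $K$-points, and we need only show that
these varieties sweep out $X$.

Consider the projective variety
$$
\CJ \; = \; \bigl\{ (x,y) : y \in Z_x \bigr\} \; \subset \;
\P\Lambda \times \P^n \, .
$$
Each of its components has dimension at least $n$. The form
$F_1(x;\cdot\,)$ is never zero, and $\Lambda$ is admissible, so the part
of $\CJ$ over any proper closed subset of $\P\Lambda$ has dimension at
most $n-1$. Four homogeneous equations on $\P\Lambda = \P^4$ always have a
solution, so $\CJ$ maps onto $\P^n$. Let $Y$ be a component of the
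preimage of $X$ that dominates $X$. If $Y$ dominates $\P\Lambda$, its
general fiber is $\P R_x$, and we are done.

Otherwise $Y$ lies over a proper closed subset of $\P\Lambda$, and for
reasons of dimension it is a component of the preimage of that subset. It
is then stable under $y \mapsto \alpha x + \beta y$. So for a general
$(x,y) \in Y$, the point $y$ lies on an irreducible cone in $X$ with
vertex $x$ and of dimension at least $n-4$. The line $\overline{xy}$ thus
moves in a family of dimension at least $n-5$ of lines on $X$ through $x$.
But $y$ is general in $X$, so this line is free, and such a family has
dimension at most $(n-5)-2$. This is a contradiction. \epf

\noindent {\bf Proof of parts b) and c) of Theorem~\ref{higher}}. Let
$n_0 = 75$ in part b), where $X$ may be singular, and $n_0 = 62$ in part
c). The section of $X$ by a general $\P^{n_0}$ is smooth, and has an
admissible subspace $\Lambda$ over $\Qb$ by Lemma~\ref{exists}. Let $K'$
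be a totally imaginary number field over which $X$ and $\Lambda$ are
defined. Smoothness and admissibility are open conditions, so they hold
for the section of $X$ by a general $\P^{n_0}$ containing $\P\Lambda$. By
Theorem~\ref{sextic}, each such section defined over $K'$ has dense
$K'$-points. The union of these sections is dense in $X$. \epf

\end{document}
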